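# The Kähler–Ricci flow on a strictly K-semistable Fano manifold decays exactly like 1/t

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $X$ be a Fano manifold of dimension $n$. Let $\omega_t=i\partial\bar\partial\varphi_t\in 2\pi c_1(X)$ solve $\partial_t\omega_t=\omega_t-\operatorname{Ric}\omega_t$, and let $S_t$ be its scalar curvature. For $1\le q\le p\le\infty$, $q<\infty$, put
$$\mathcal N_{p,q}(t)=\|S_t-n\|_{L^p(X,(\omega_t^n/\omega_0^n)^q\omega_0^n)}.$$

**Previous results.**

* Darvas [Da, Theorem 1.1] proved that $X$ is Kähler–Einstein (KE) if and only if $\int_0^\infty\mathcal N_{p,q}\,dt<\infty$. This extends results of Phong–Song–Sturm–Weinkove [PSSW] and Clarke–Rubinstein [CR]. See [DH] for Mabuchi lengths.
* If the K-energy is bounded below, then $\int_0^\infty\|S_t-n\|_\infty^r\,dt<\infty$ for $r>2$ [PSSW].
* The flow has a unique, possibly singular, limit [CW, CSW].
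* *If the limit is smooth and KE*, Sun–Wang [SW] proved convergence at some polynomial rate. Under the same hypothesis, Lam [La] recently proved that the flow stays at bounded Mabuchi distance from an explicit path with leading term $\xi\log t$.

We determine the exact order of decay with no assumption on the limit. Here $D$ is the Ding functional, and $\asymp$ means that the ratio lies between positive constants depending on $(X,\omega_0)$.

**Theorem 1.** *Suppose $X$ is K-semistable and not KE. Then for every initial metric, all $p\in[1,\infty]$ and all $t\ge2$,*
$$\|S_t-n\|_{L^p(\omega_t^n)}\asymp\frac1t,\qquad D(\varphi_t)-\inf D\asymp\frac1t,$$
$$\tfrac12\log t-C\le\operatorname{osc}(\varphi_t-\varphi_0)\le C\log t.$$

In the KE case the flow converges smoothly and exponentially (see [Da]). In the K-unstable case $\|S_t-n\|_{L^p}\asymp1$ (§3.1). So the $L^p$-Calabi length $\int_0^T\mathcal N_{p,1}$ is bounded, of order $\log T$, or of order $T$, according as $X$ is KE, strictly K-semistable, or K-unstable. Darvas's criterion improves as follows.

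**Corollary 2.** *For any Fano manifold, the following are equivalent.*

1. *$X$ is KE.*
2. $\liminf_{t\to\infty}t\,\mathcal N_{p,q}(t)=0$.
3. $\liminf_{T\to\infty}(\log T)^{-1}\int_0^T\mathcal N_{p,q}\,dt=0$.
4. $\liminf_{T\to\infty}(\log T)^{-1}\int_0^T\operatorname{osc}S_t\,dt<1/2$.

For $q=1$, every strictly K-semistable $X$ attains the scales $1/t$ and $\log T$, so they are optimal. We do not claim that the constant $1/2$ is optimal. Theorem 1 also improves the range $r>2$ of [PSSW] to the sharp range $r>1$.

The main novelty is the case of a singular limit, where Kuranishi theory and the Łojasiewicz–Simon inequality are unavailable. This case occurs: the threefold family 2.26 has a K-semistable smooth member and no smooth KE member [A+, §5.10].

**Method.** As in [CS, CSW], we place the flow near a Luna slice. We then compare three small quantities: the Ding energy, a plurisubharmonic (psh) function $F$ on an orbit in the slice, and a small eigenvalue $\nu$. The key step is a uniform Schwarz lemma for $F$ (§5).

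## 2. Two variation formulas

View a smooth metric $\phi$ on $-K_X$ as a volume form $e^{-\phi}$. For a $(1,0)$-vector field $V$, put
$$\mathcal L(\phi)=-\log\int e^{-\phi},\quad\sigma_\phi=e^{\mathcal L(\phi)-\phi},\quad\operatorname{div}_\phi V=\partial_iV^i-\phi_iV^i,\quad[V]=\partial_{\bar j}V^i\,\overline{\partial_{\bar i}V^j}.$$
Integration by parts gives
$$\int|\operatorname{div}_\phi V|^2\sigma_\phi=\int\big(\phi_{i\bar j}V^i\overline{V^j}+[V]\big)\sigma_\phi.\tag{1}$$
A *gradient* for a Kähler metric $g$ is a field $\nabla f=g^{i\bar j}f_{\bar j}\partial_i$, with $f$ complex valued. For gradients, $[V]=|\bar\partial V|_g^2\ge0$.

If $\omega_\phi=i\partial\bar\partial\phi>0$, let $\mu_\phi$ be $\omega_\phi^n$ normalized to mass one. Let $\mathcal E$ be the Monge–Ampère energy, so that $d\mathcal E=\mu_\phi$ and $D=\mathcal L-\mathcal E$. Convexity of $D$ along geodesics [Bn] gives
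$$D(\phi)-D(\chi)\le\|\mu_\phi-\sigma_\phi\|_{L^1}\operatorname{osc}(\phi-\chi).\tag{2}$$

The first formula is a form of Berndtsson's [Bn].

**Lemma 3.** *Let $\Phi$ be a smooth family of metrics on $-K_X$ depending on $\tau\in\mathbb C$, and let $\hat V=\partial_\tau+V$. Then*
$$\partial_\tau\partial_{\bar\tau}\mathcal L(\Phi)=\int\big(\partial\bar\partial\Phi(\hat V,\overline{\hat V})+[V]\big)\sigma_\Phi-\operatorname{Var}_{\sigma_\Phi}(\partial_\tau\Phi-\operatorname{div}_\Phi V).$$

*Proof.* For $V=0$, differentiate directly. The terms linear in $V$ cancel by integration by parts, and the quadratic terms cancel by (1). ∎

For *any* Kähler metric $g$, solving a weighted Laplace equation gives a unique $g$-gradient $V$ for which the variance vanishes. We call it the *adapted $g$-gradient*. It depends linearly on $\partial_\tau\Phi$.

Let $1+\nu_1\le1+\nu_2\le\cdots$ be the nonzero eigenvalues of Futaki's operator $\Box=-\operatorname{div}_\phi\nabla$ on complex functions. By (1), the $\nu_k=\nu_k(\phi)\ge0$ are the min-max values of $\|\bar\partial V\|^2/\|V\|^2$ on gradients. Norms without subscript are in $L^2(\sigma_\phi)$.

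**Lemma 4.** *(a) For any two positively curved metrics,*
$$\frac{\nu_k(\phi')}{1+\nu_k(\phi')}\le e^{2\operatorname{osc}(\phi-\phi')}\frac{\nu_k(\phi)}{1+\nu_k(\phi)}.$$
*(b) Along a smooth path, at almost every time there is a unit eigenfunction $f$ for $1+\nu_k$ with*
$$|\dot\nu_k|\le\|f\|_\infty\sqrt{\nu_k(1+\nu_k)}\;\|\bar\partial\nabla\dot\phi\|.$$

*Proof.* Write $\nu=\nu_k$, $\lambda=1+\nu$ and $h=\dot\phi$, and integrate against $\sigma_\phi$. The function $\nu$ is locally Lipschitz. At almost every time there is a unit eigenfunction $f$, with $V=\nabla f$, such that
$$\dot\nu=\int\big(-h_{i\bar j}V^i\overline{V^j}-h|V|^2+\lambda h|f|^2\big).$$
Since $\operatorname{div}_\phi V=-\lambda f$, integration by parts and polarization of (1) give
$$\int V(h)\bar f=\int h(\lambda|f|^2-|V|^2),\qquad\int\langle\bar\partial W,\bar\partial V\rangle=\nu\int\langle W,V\rangle\quad\text{for all }W.\tag{3}$$
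We also have $\int h_{i\bar j}V^i\overline{V^j}=\lambda\int V(h)\bar f-\int h_i\,\partial_{\bar j}V^i\,\overline{V^j}$. By (3) with $W=hV$, the last integral equals $\int h(\nu|V|^2-|\bar\partial V|^2)$. Hence
$$\dot\nu=-\int h\big(|\bar\partial V|^2+\lambda\nu|f|^2-2\nu|V|^2\big).\tag{4}$$
The first two terms in the bracket have total mass $2\lambda\nu$, as does the third. So $|\dot\nu|\le2\lambda\nu\operatorname{osc}h$. Integrating along the segment from $\phi$ to $\phi'$ proves (a).

Now take $W=hV-f\nabla h$ in (3). The symmetric part of $\bar\partial W$ is $h\,\bar\partial V-f\,\bar\partial\nabla h$. So (4) becomes
$$\dot\nu=-\int f\langle\bar\partial\nabla h,\bar\partial V\rangle.$$
Since $\|\bar\partial V\|^2=\lambda\nu$, this proves (b). ∎

## 3. The flow and the slice

### 3.1. Standard estimates

Put $u=\log(\mu_{\varphi_t}/\sigma_{\varphi_t})$, and normalize the flow by $\dot\varphi_t=u$. Set
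$$H=-\int u\,\sigma\ge0,\qquad y=\sqrt H,\qquad\tilde u=u+H.$$
Then $\Delta u=n-S$ and $\dot u=\Delta u+\tilde u$. Differentiating gives (cf. [Do])
$$-\dot H=Z:=\|\nabla u\|^2-\|\tilde u\|^2\ge0,\qquad\dot D=-H-\int u\,\mu\le-y^2.\tag{5}$$

Perelman's estimates [ST] bound $u$, $\nabla u$ and $\Delta u$. The Sobolev constant is also bounded [Ye, ZQ]. Since $e^H-1=\int(e^{\tilde u}-1-\tilde u)\sigma$, we have $y\asymp\|\tilde u\|$. Thus $\|u\|+\|\mu-\sigma\|_{L^1}\le Cy$.

Parabolic Moser iteration gives $\|u(t+1)\|_\infty\le Cy(t)$. The smoothing lemma [PSSW, Lemma 1] bounds $\|\nabla u\|_\infty+\|\Delta u\|_\infty$ at time $t+2$ by $C\|u(t)\|_\infty$. Therefore
$$\|u\|_\infty+\|\nabla u\|_\infty+\|S-n\|_\infty\le Cy(t-3).\tag{6}$$
In the other direction,
$$y^2\le C\int|\nabla u|^2\mu\le C\|u\|_\infty\|S-n\|_{L^1(\mu)}.\tag{7}$$

If $y\to0$, then (2) shows that $D$ has nonnegative slope along the ray of every test configuration. So $X$ is K-semistable [Be]. By (7), $\|S-n\|_{L^p}\asymp1$ in the K-unstable case.

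**From now on $X$ is K-semistable and not KE.** Then $D$ is bounded below [Li]. Put $E=D-\inf D$.

By (5), $y$ decreases and $\int y^2dt<\infty$. Hence $y=o(t^{-1/2})$, and (6) gives $\operatorname{osc}(\varphi_t-\varphi_0)=o(t^{1/2})$. By (2), $E(\varphi_t)\to0$.

### 3.2. The limit

Since $u\to0$, the results of Chen–Wang [CW] and Chen–Sun–Wang [CSW, §3] take the following form. There is a KE $\mathbb Q$-Fano variety $X_0$. For sufficiently divisible $m\ge4$, suitable $L^2$-orthonormal bases of $H^0(-mK)$ give embeddings $\iota_t:X\to\mathbb P=\mathbb P^r$ and $X_0\subset\mathbb P$ with these properties:

* $\iota_t(X)\to X_0$ in the Hilbert scheme.
* Modulo constants, $\varphi_t-\iota_t^*\frac1m\log|z|^2$ is uniformly bounded. Along subsequences it converges uniformly to a continuous $\frac1m\omega_{FS}$-psh function on $X_0$.

The group $G=\operatorname{Aut}^0(X_0)$ is the complexification of its subgroup $K$ of isometries [CDS]. It acts naturally on $\mathbb C^{r+1}=H^0(X_0,-mK)^*$, and $K$ acts unitarily. Put $d=\dim_{\mathbb C}G$ and write $\mathfrak{gl}_{r+1}=\mathbb C\oplus\mathfrak g\oplus\mathfrak p$.

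Embed the Hilbert scheme in a projective space $\mathbb P(\mathbb W)$ by Plücker coordinates, with $X_0$ corresponding to $[x_0]$. Choose a $G$-invariant complement $N$ to $\mathfrak{gl}_{r+1}x_0$. Identify $w\in N$ with $[x_0+w]$, and write $X_w$ for the corresponding subscheme when there is one. The induced action of $G$ on $N$ is linear. Fix a $K$-invariant norm on $N$.

Near $0$, the $\mathfrak p$-directions are complementary to $N$. Hence $\iota_t(X)=e^{\zeta_t}X_{w_t}$ with $\zeta_t\to0$ and $w_t\to0$. For the same reason, in a Zariski neighbourhood of $0$, every $G$-orbit in $N\cap(GL_{r+1}\cdot[X])$ is open in that variety. So the $w_t$ eventually lie in finitely many orbits, each with $0$ in its closure.

It suffices to prove uniform estimates on one such orbit $O=Gv$. Note that $0\notin O$, because $X$ is not KE.

By Hilbert–Mumford there is a one-parameter subgroup $\gamma(e^\tau)=e^{\tau\xi_0}$ of $G$, with $\gamma(S^1)\subset K$, that contracts $v$ to $0$. Let $P$ be its parabolic subgroup and put $Y=Pv$. Since $G=KP$, we have $O=KY$. The set $Y$ lies in the sum of the positive weight spaces. Writing
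$$w^a=\gamma(e^{-a})w,$$
we have $|w^a|\le e^{-a}|w|$ for $w\in\overline Y$ and $a\ge0$.

### 3.3. Volume forms

Let $\mathcal B$ be the normalization of $\overline O$. It is affine with a dense orbit. So it has a single point $o$ over $0$, and $o$ lies in every orbit closure. In particular, all fibres of the family $\pi:\mathcal X\to\mathcal B$ are normal and irreducible.

On the smooth locus of $\pi$, the bundle $K_{\mathcal X/\mathcal B}^m(1)$ is trivial on general fibres. It is therefore pulled back from a $G$-line bundle on $\mathcal B$. The group acts trivially on the fibre of this bundle at $o$. By reductivity there is an invariant section that is nonzero at $o$, and hence everywhere.

This section makes $\frac1m\log|z|^2$ a metric $\psi_w$ on $-K_{X_w}$, with $g^*\psi_{gw}=\frac1m\log|gz|^2$. Write $\omega_w,\sigma_w,\mu_w$ for the associated objects. For a linear form $s$, let $|s|$ denote the function $|s(z)|/|z|$ on $\mathbb P$. "Small $w$" means $w\in O$ close to $0$.

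**Lemma 5.** *As $w\to0$, $e^{-\psi_w}\to e^{-\psi_0}$ weakly on $\mathbb P$. For a general linear form $s_0$ there is a ball $\mathcal U$ around $s_0$ such that $\int_{X_w}|s|^{-6/m}e^{-\psi_w}\le C$ for small $w$ and $s\in\mathcal U$.*

*Proof* (the method is that of [Li, LWX]). Let $\mathfrak j$ be the ideal of the non-smooth locus of $\pi$, and $\mathcal H$ the universal hyperplane section. By Bertini, $(X_0,\frac3m\mathcal H_{s_0},\mathfrak j^\delta)$ is klt for small $\delta>0$. The same holds over a Zariski neighbourhood of $(o,s_0)$.

It suffices to bound $\int|s|^{-6/m}|\mathfrak j|^{-2\delta}e^{-\psi_w}$, since this also prevents concentration on the singular set. By Fatou's lemma we may take $(w,s)$ generic.

Apply weak semistable reduction [AK]. After an alteration, the base is smooth with a simple normal crossing boundary $\Sigma=\sum\Sigma_i$. The family has a toroidal, equidimensional birational model with reduced fibres, on which $\mathcal H$, $\mathfrak j$ and the discrepancy divisor are monomial.

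In a toric chart, the integrand is at most $Ce^{-2A}$ times the relative logarithmic volume form. Here $A$ is the linear function on the cone of the chart given by the log discrepancies of $(\mathcal X,\frac3m\mathcal H+\pi^*\Sigma,\mathfrak j^\delta)$.

Each boundary divisor dominates the base or some $\Sigma_i$. By the klt property and inversion of adjunction, its log discrepancy is positive, except that it is zero for the strict transform of $\pi^{-1}\Sigma_i$. So $A\ge0$, and the linear map to the cone of the base is injective on the face $\{A=0\}$. The integrals of $e^{-2A}$ over the fibres of this map are therefore uniformly bounded. ∎

## 4. Three comparable quantities

For $w\in O$ and $\xi\in\mathfrak g$, define
$$F(w)=\mathcal L(\psi_w)-\mathcal L(\psi_0),\qquad Q_w(\xi)=\partial_\tau\partial_{\bar\tau}\big|_{0}F(e^{\tau\xi}w).$$
The function $F$ is $K$-invariant. By Lemma 5, $F(w)\to0$ and $Q_w\to Q_0=0$ as $w\to0$.

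Regard $\xi$ as a vector field on $(\mathbb P,\frac1m\omega_{FS})$. For every field $V$ on $X_w$, Lemma 3 gives
$$Q_w(\xi)\le\int\big(|\xi+V|^2+[V]\big)\sigma_w,\quad\text{with equality for every adapted gradient.}\tag{8}$$
In particular $F$ is psh on $O$. For $w\in Y$, the function $a\mapsto F(w^a)$ has second derivative $4Q_{w^a}(\xi_0)$ and tends to $0$. It is therefore convex, nonnegative and nonincreasing.

Put $\nu(w)=\nu_d(\psi_w)$.

**Lemma 6.** *For small $w$,*
$$\nu_{d+1}(\psi_w)\ge c,\qquad c|\xi\cdot w|^2\le Q_w(\xi)\le C\nu(w)|\xi|^2.$$
*Consequently $\nu(w)>0$ and $F(w)\ge c|w|^2$.*

*Proof.* Let $\zeta\in\mathfrak{gl}_{r+1}$, and let $\zeta^\perp$ be its component normal to $X_w$. The tangent vector $\zeta\cdot[X_w]$ to the Hilbert scheme sends an equation $R$ of $X_w$, of a fixed degree, to $\zeta R|_{X_w}$. Pointwise, $|\zeta R|\le C|R||\zeta^\perp|$, where $|R|$ is the norm of the coefficients. By Lemma 5, the $L^2(\sigma_w)$ norm on polynomials of this degree modulo equations is uniformly equivalent to the quotient norm. Hence
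$$|\zeta\cdot[X_w]|\le C\|\zeta^\perp\|.\tag{9}$$
With (8), this gives the lower bound for $Q_w$. Applying it to $\xi_0$ at the points $w^a$, $0\le a\le1$, gives the bound for $F$.

Now let $V=\nabla f$ be an $\omega_w$-gradient, and let $z_i$ be the coordinate sections of $-mK$. Then
$$\bar\partial(\nabla_Vz_i+mfz_i)=\bar\partial V\lrcorner\nabla z_i,\qquad|\nabla z_i|\le C.$$
Apply Hörmander's estimate for $(n,1)$-forms with values in $-(m+1)K$. It shows that $\nabla_Vz_i+mfz_i$ is within $C\|\bar\partial V\|$ of its holomorphic projection $\sum_j\zeta_{ij}z_j$. As sections of $T\mathbb P|_{X_w}$, this gives $\|V-\zeta\|\le C\|\bar\partial V\|$.

By (9) and transversality, the $\mathfrak p$-component of $\zeta$ is $O(\|\bar\partial V\|)$. So its $\mathfrak g$-component $\xi(V)$, which is linear in $V$, satisfies
$$\|V-\xi(V)\|\le C\|\bar\partial V\|.$$
On the span of the first $d+1$ eigenfields, the map $V\mapsto\xi(V)$ has a kernel. Hence $\nu_{d+1}\ge c$.

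If $\nu(w)$ is small, this map is an isomorphism from the span of the first $d$ eigenfields onto $\mathfrak g$, with bounded inverse. Then (8), applied with $-V$, gives the upper bound for $Q_w$. If $\nu(w)$ is not small, that bound is trivial. ∎

We next compare $\nu$ with a Hodge norm. Fix an orthonormal basis $\xi_1,\dots,\xi_d$ of $\mathfrak g$. Call $(w,s)$ *transverse* if $s$ cuts out a smooth divisor on $X_w$. For such pairs put
$$\mathcal I(w,s)=\int_{X_w}|s|^{-2/m}e^{-\psi_w},\qquad\mathcal W(w,s)=-\sum_j\partial_\tau\partial_{\bar\tau}\big|_0\log\mathcal I(e^{\tau\xi_j}w,s).$$

**Lemma 7.** *After shrinking $\mathcal U$, the following hold for small $w$.*

*(a) $\nu(w)\le C\mathcal W(w,s)$ for all transverse pairs with $s\in\mathcal U$.*

*(b) $\mathcal W(w,s)\le C\operatorname{tr}Q_w$ for some transverse pair with $s$ in the interior of $\mathcal U$.*

*In particular $\nu(w)\asymp\operatorname{tr}Q_w\to0$ as $w\to0$.*

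*Proof.* For small $\eta>0$, consider on $X_w$ the psh family
$$\Phi=\tfrac1m\log\big(|s(e^{\tau\xi}z)|^2+\eta|e^{\tau\xi}z|^2\big).$$
By Lemma 5, $\mathcal I_\eta:=\int e^{-\Phi}\asymp1$. So at $\tau=0$,
$$c\,\sigma_w\le\sigma_\Phi\le C|s|^{-2/m}\sigma_w.$$
Near a transverse pair, $\mathcal I_\eta\to\mathcal I$ with all derivatives as $\eta\to0$. To see this, use $s$ as a local coordinate and apply dominated convergence.

(a) If $\xi s_0\in\mathbb Cs_0$, then the probability measure proportional to $|s_0|^{-2/m}\sigma_0$ is invariant under $e^{\mathbb C\xi}$. This measure charges no hyperplane, so its stabilizer in $PGL_{r+1}$ is compact (Furstenberg's lemma). Thus $\xi=0$.

We can therefore choose finitely many smooth functions $\rho_i$ on $\mathbb P$, supported away from $\{s_0=0\}$, such that the map
$$(\xi,b)\mapsto\Big(\int_{X_0}\Big(\frac{\xi s_0}{ms_0}-b\Big)\rho_i\,|s_0|^{-2/m}\sigma_0\Big)_i$$
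is injective on $\mathfrak g\oplus\mathbb C$.

Let $V_\xi$ be the $\omega_w$-gradient adapted to $\Phi$. For some constant $b$ and all $i$,
$$\int(\partial_\tau\Phi-b)\rho_i\,\sigma_\Phi=-\int V_\xi(\rho_i)\,\sigma_\Phi.$$
By continuity, $|\xi|\le C\|V_\xi\|_{L^2(\sigma_w)}$ for $(w,s,\eta)$ near $(0,s_0,0)$. Lemma 3 gives $\|\bar\partial V_\xi\|^2_{L^2(\sigma_w)}\le C\partial_\tau\partial_{\bar\tau}\mathcal L(\Phi)$. Apply min-max to the $d$-dimensional space $\{V_\xi\}$ and let $\eta\to0$.

(b) Fix a smooth bump function $\kappa\ge0$ supported inside $\mathcal U$. Let $\mathbb E$ denote expectation in $s$ for the probability measure proportional to $\kappa\,\mathcal I_\eta\,ds$. Then
$$\mathbb E\,\partial_\tau\partial_{\bar\tau}\mathcal L(\Phi)=-\partial_\tau\partial_{\bar\tau}\log\int\kappa\,\mathcal I_\eta\,ds+\operatorname{Var}_s\big(\partial_\tau\mathcal L(\Phi)\big).\tag{10}$$
Let $V$ be the $\omega_w$-gradient giving equality in (8).

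We have $\int\kappa\,\mathcal I_\eta\,ds=\int e^{-\psi-h}$ over $e^{\tau\xi}X_w$, where
$$e^{-h}=\int\kappa(s)(|s|^2+\eta)^{-1/m}ds.$$
The function $h$ is bounded in $C^2(\mathbb P)$ independently of $\eta$, because a unitary change of variable moves derivatives onto $\kappa$. So Lemma 3, with the field $V$, bounds the first term on the right of (10) by $CQ_w(\xi)$.

For the second term, let $\Psi=\frac1m\log|e^{\tau\xi}z|^2$. The constant $b=\partial_\tau\Psi-\operatorname{div}_\Psi V$ does not depend on $s$, and
$$\partial_\tau\mathcal L(\Phi)-b=\int\hat V(\Phi-\Psi)\,\sigma_\Phi,\qquad|\hat V(\Phi-\Psi)|\le C|\xi+V|/|s|.$$
By Cauchy–Schwarz,
$$|\partial_\tau\mathcal L(\Phi)-b|^2\le C\int|\xi+V|^2|s|^{-2+2/m}\sigma_w\cdot\int|s|^{-6/m}\sigma_w.$$
The last factor is bounded by Lemma 5, and $\mathbb E|s|^{-2+2/m}\le C$ at every point of $\mathbb P$. Thus (10) is at most $CQ_w(\xi)$. Sum over the $\xi_j$, let $\eta\to0$, and apply Fatou's lemma. ∎

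## 5. A uniform Schwarz lemma

**Proposition 8.** *There are $C,\delta>0$ such that $F(w^a)\le Ce^{-\delta a}\nu(w)$ for all small $w\in Y$ and all $a\ge0$.*

We use four known results. "Subanalytic" means globally subanalytic.

**(I) Integration** [CLR, CM]. A finite parametric integral of a subanalytic function is a polynomial in subanalytic functions and logarithms of positive subanalytic functions.

**(N) Hodge norm estimates** [CKS, Theorem 5.21; Ka, §3.4]. Consider a polarized variation of Hodge structure on $(\Delta^*)^k$ with unipotent monodromy. On a sector $|z_1|\le\dots\le|z_k|\le c$ with bounded arguments, Deligne's extension has a frame $e_j$ with
$$\Big\|\sum a_je_j\Big\|^2\asymp\sum_j|a_j|^2\prod_i\big|\log|z_i|\big|^{l_{ij}},\qquad l_{ij}\in\mathbb Z.$$

**(R) Rectilinearization** (Hironaka; see [BiM, Pa]). Take finitely many subanalytic functions on a bounded subanalytic $k$-manifold $M$. There are finitely many maps $(0,1]^k\to M$, real analytic near $[0,1]^k$, whose images together are dense in $M$. Under each map, each function pulls back to $0$ or to a Laurent monomial times an analytic unit.

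**(T) Finiteness of coefficients** (a consequence of Noetherianity; see [DD, Lemma 4.12]). Let $A(t,p)=\sum_jA_j(p)t^j$ be analytic near $\{0\}\times\Pi$, with $\Pi$ compact. Then for some $J$, uniformly in $p\in\Pi$,
$$A=\sum_{j\le J}A_j(p)t^j(1+O(t)).$$

*Proof of Proposition 8.* The idea is to find, through a generic $w$, a real arc to $0$ along which $F$ decays uniformly. The maximum principle then transfers this decay to the ray $w^a$.

**Step 1: the shape of $\mathcal W$.** Over transverse pairs, the cyclic covers $\{\zeta^m=s\}\subset-K_{X_w}$ form a smooth projective family. They carry the holomorphic $n$-form $\Omega=\zeta^{-1}$, which depends algebraically on $(w,s)$. Its squared Hodge norm is a constant multiple of $\mathcal I\asymp1$.

The form $\Omega$ spans the $(n,0)$-part of its $\mathbb Z/m$-eigenspace, since that part is $H^0(\mathcal O_{X_w})$. Griffiths' curvature formula therefore gives
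$$\mathcal W=\sum_j\|\Omega\wedge\nabla_{\xi_j}\Omega\|^2/\|\Omega\|^4.$$
Here $\nabla$ is the Gauss–Manin connection, and the wedge lies in $\Lambda^2H^n_{\rm prim}$.

Restrict to $w\in Y$ and compactify the base with normal crossing boundary. By regularity of $\nabla$, algebraic sections have meromorphic coefficients in Deligne's frames. Apply (N) on finitely many sectors of local finite covers. On a dense open subanalytic subset $M$ of $\{w\in Y:|w|<r_0\}\times\mathcal U$, with $r_0$ small, we obtain
$$\mathcal W\asymp\sum_jh_j\prod_i|\log g_i|^{l_{ij}}.\tag{11}$$
The sum is finite, and $h_j\ge0$ and $0<g_i\le\frac12$ are subanalytic.

The function $1-e^{-F}\asymp F$ has the form described in (I). Apply (R) to the subanalytic functions occurring in it, to those in (11), and to $|w|^2$.

**Step 2: arcs.** Let $(w,s)$ be the image of $x\in(0,1]^k$ under one of these maps, with $w$ very small. Then $|w|^2$ is a unit times a monomial with nonnegative exponents and total degree $A\ge1$. Let $x_1$ be the smallest of the variables occurring in that monomial. Then
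$$x_1^A\le C|w|^2.\tag{12}$$

Replace $x_1$ by $t$ and freeze the other variables. This gives an arc $(w(t),s(t))$ with $w(x_1)=w$ and $w(0)=0$. All constants below are independent of the frozen variables.

The power series $w(t)$ extends holomorphically to a disc $|z|\le R$ of fixed radius, on which $|w(z)|<r_0$. It takes values in the Zariski closure of $Y$, and in $Y$ apart from finitely many $z$.

Each term of (11) changes by a bounded factor on $[x_1/2,x_1]$. So Lemma 7(a) gives
$$\nu(w(t))\le C\mathcal W(w,s)\qquad(x_1/2\le t\le x_1).\tag{13}$$

**Step 3: decay along the arc.** We claim that there is $r_1\in(0,R/2)$ such that, for $0<t\le r_1$ and $0<\theta\le1$,
$$F(w(\theta t))\le C\theta^{1/2}\max_{[t/2,t]}F(w(\cdot)).\tag{14}$$

The function $f(t)=1-e^{-F(w(t))}$ is a linear combination of a fixed finite list of functions $t^{-j}(\log t)^l\alpha(t,x_2,\dots,x_k)$, with $\alpha$ analytic. Normalize the coefficient vector to have length one, and treat it as an additional parameter in (T). Multiplying back, we get
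$$f(t)=\sum_{j,l}c_{jl}\,t^j(\log t)^l(1+O(t)),$$
with a fixed finite index set and uniform errors. Since $f(t)\to0$, only indices $j\ge1$ occur.

Now substitute $te^{-a}$ for $t$ and expand in $a$. Translation by $\log t$ on polynomials of bounded degree has norm at most $|\log t|^C$, as does its inverse. Hence
$$f(te^{-a})=\sum_{j\ge1,\,l}b_{jl}\,e^{-ja}a^l+O\big(t^{1/2}e^{-a}|b|\big)\qquad(a\ge0).$$
The functions $e^{-ja}a^l$ are linearly independent on $[0,\log2]$. So $|b|\le C\max_{[t/2,t]}f$ for small $t$. Also $f(te^{-a})\le C|b|e^{-a/2}$. This proves (14).

Take $t=r_1$ in (14), and use (12) and the boundedness of $F$. By density we obtain $\alpha>0$ with
$$F(w)\le C|w|^\alpha\qquad(w\in Y,\ |w|<r_0).\tag{15}$$

**Step 4: from the arc to the ray.** Put $\varepsilon=\max_{[x_1/2,x_1]}F(w(\cdot))$. Lemma 6 and (12) give $\varepsilon\ge cx_1^A$.

Fix $\theta\in(0,1]$. Let $g$ be the Green function of $\mathbb C\setminus[0,\theta x_1]$ with pole at infinity. It satisfies
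$$g\ge\log\frac R{\theta x_1}\ \text{ on }|z|=R,\qquad g\le\log\frac4\theta\ \text{ on }[0,x_1].$$
Put $\beta=A/\alpha$ and
$$U(z)=F\big(w(z)^{\beta g(z)}\big).$$
Off the segment, $g$ is locally the real part of a holomorphic function. Since $F$ is psh and $\gamma(S^1)$-invariant, $U$ is subharmonic there. The finitely many exceptional points do not affect the maximum principle, because $U$ is bounded.

On the segment, (14) gives $U\le C\theta^{1/2}\varepsilon$. On $|z|=R$, (15) gives $U\le C(\theta x_1)^A\le C\theta^{1/2}\varepsilon$. So $U\le C\theta^{1/2}\varepsilon$ on the disc.

Since $\theta$ is arbitrary and $F$ is nonincreasing along rays, we get, with $\delta=1/(2\beta)$,
$$F(w(t)^a)\le Ce^{-\delta a}\varepsilon\qquad(x_1/2\le t\le x_1,\ a\ge0).\tag{16}$$

**Step 5: bounding $\varepsilon$.** Choose $w'=w(t)$ attaining $\varepsilon$, and put $\ell(a)=F(w'^{\,a})$. By (16), $\ell(L)\le\varepsilon/4$ for a fixed $L$. Thus $\ell(0)-2\ell(L)+\ell(2L)\ge\varepsilon/2$. So $\ell''(a)\ge\varepsilon/(2L^2)$ for some $a\le2L$. Lemma 6, Lemma 4(a) and (13) now give
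$$\varepsilon\le C\nu(w'^{\,a})\le C\nu(w')\le C\mathcal W(w,s).$$

By Lemmas 6 and 7(b), the open set of pairs with $\mathcal W(w,s)<C\nu(w)$ projects onto all small $w\in Y$. So (16) proves the proposition for a dense set of $w$, and continuity proves it for all. ∎

## 6. Metrics of small Ding energy

**Proposition 9.** *For small $w\in Y$ there is a positively curved metric $\chi$ on $-K_{X_w}$ with*
$$\operatorname{osc}(\chi-\psi_w)\le C,\qquad E(\chi)\le CF(w).$$

*Proof.* **Step 1: a qualitative version.** We find $A_0$ such that
$$\lim_{w\to0}\ \inf\{E(\phi):\operatorname{osc}(\phi-\psi_w)\le A_0\}=0.\tag{17}$$

Let $R_v$ be the Chow form of $X_v$. By [ZS], $\mathcal E(\frac1m\log|gz|^2)$ on $X_v$ is an affine function of $\log\|gR_v\|$, where $\|\cdot\|$ is the Chow norm. This norm is continuous and positive. The same formula holds on $X_0$.

On $X_0$, the functional $\mathcal L$ is $G$-invariant and $D$ is bounded below. So the character by which $G$ acts on $R_0$ is trivial. By reductivity, some invariant linear form is nonzero at $R_0$. It follows that $gR_v$ converges to a nonzero multiple of $R_0$ as $gv\to0$.

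Let $h$ be smooth and strictly $\frac1m\omega_{FS}$-psh on $\mathbb P$. By the preceding paragraph, Lemma 5 and the convergence of cycles $X_w\to X_0$, the quantity $E(\psi_w+h)$ has a limit as $w\to0$ in $O$.

Choose $t_j\to\infty$ with $w_{t_j}\in O$ such that $\varphi_{t_j}-\psi_{w_{t_j}}$ converges uniformly, modulo constants, to a function $h_0$ on $X_0$. By [CGZ], $h_0$ is a decreasing limit of restrictions of smooth $\frac1m\omega_{FS}$-psh functions on $\mathbb P$. By Dini's theorem and a slight rescaling, for any $\eta>0$ we can take $h$ as above with $|h-h_0|<\eta$ on $X_0$.

Since $E(\varphi_{t_j})\to0$, the limit of $E(\psi_w+h)$ is at most $2\eta$. This proves (17) with $A_0=\operatorname{osc}h_0+1$.

**Step 2: a uniform sup estimate.** For small $w$ and every $\omega_w$-psh function $h$,
$$\sup h\le\int h\,\mu_w+C.\tag{18}$$

Choose a linear projection to $\mathbb P^n$ whose centre misses $X_0$. The pullback of the Fubini–Study potential is within a uniform constant of $\psi_w$. So, by integration by parts, we may replace $\omega_w$ by the pulled-back form.

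Normalize $\sup h=0$. The fibrewise maximum and the fibrewise mean of $h$ are $\frac1m\omega_{FS}$-psh on $\mathbb P^n$. The maximum has supremum $0$, so it is bounded in $L^1$. Thus, over a fixed ball where $X_0\to\mathbb P^n$ is étale, $h\ge-C$ at some point of some sheet.

The regular part of $X_0$ is connected, and $X_w\to X_0$ smoothly there. The submean inequality along chains of balls therefore bounds $h$ in $L^1$ on every sheet. Hence the fibrewise mean has supremum at least $-C$, and so has integral at least $-C'$. This is (18).

**Step 3: a penalized functional.** For $0<\epsilon\le\frac12$ and positively curved $\phi$, put $\chi=(1-\epsilon)\phi+\epsilon\psi_w$ and
$$\mathcal P(\phi,w)=\mathcal L(\chi)-(1-\epsilon)\mathcal E(\phi)-\epsilon\mathcal E(\psi_w)-\inf D,\qquad\mathcal D(w)=\inf_\phi\mathcal P(\phi,w).$$
Let $I=\int(\phi-\psi_w)(\mu_w-\mu_\phi)$. Then
$$E(\chi)+c_n\epsilon I\le\mathcal P(\phi,w)\le E(\phi)+\epsilon\operatorname{osc}(\phi-\psi_w).\tag{19}$$
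The upper bound follows from monotonicity of $\mathcal L$ and $\mathcal E$. For the lower bound, let $e(t)=\mathcal E((1-t)\phi+t\psi_w)$. This is a concave polynomial of degree at most $n+1$, so
$$\mathcal P-E(\chi)\ge\epsilon\int_0^1t(1-t)|e''|\,dt\ge c_n\epsilon\int_0^1|e''|\,dt=c_n\epsilon I.$$

Since $D$ is bounded below, Aubin's equation $\operatorname{Ric}\omega_\phi=(1-\epsilon)\omega_\phi+\epsilon\omega_w$ has a smooth solution [BaM]. By geodesic convexity [Bn], this solution minimizes $\mathcal P$.

As $\operatorname{Ric}\omega_\phi\ge\frac12\omega_\phi$, the Green function bound [BaM] gives $\sup(\psi_w-\phi)\le\int(\psi_w-\phi)\mu_\phi+C$. With (18), this yields $\operatorname{osc}(\phi-\psi_w)\le I+C$. By (19) there is $A_1$, independent of $\epsilon$ and $w$, such that the minimizer satisfies
$$\mathcal D(w)\le(A_0+2)\epsilon\ \Longrightarrow\ \operatorname{osc}(\phi-\psi_w)\le A_1.\tag{20}$$

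**Step 4: semiconcavity.** Suppose the hypothesis of (20) holds at $w$, and let $\phi$ be the minimizer. Let $V=-\nabla f$ be the $\omega_\phi$-gradient adapted to $\Psi=\frac1m\log|e^{\tau\xi_0}z|^2$. Consider the competitors
$$\Phi=\phi+2\operatorname{Re}(\tau f)+|\tau|^2|\nabla f|^2_{\omega_\phi}.$$
At $\tau=0$ we have $\partial\bar\partial\Phi(\hat V,\overline{\hat V})=0$ and $\partial_\tau\partial_{\bar\tau}\mathcal E(\Phi)=0$. Moreover $\mathcal E(\Psi)$ is subharmonic, and $\sigma_\chi\le e^{A_1}\sigma_w$. Lemma 3 and the equality case of (8) give
$$\partial_\tau\partial_{\bar\tau}\big|_0\mathcal P(\Phi,e^{\tau\xi_0}w)\le\int\big(\epsilon|\xi_0+V|^2+[V]\big)\sigma_\chi\le e^{A_1}Q_w(\xi_0).$$

The function $\mathcal P(\Phi,e^{\tau\xi_0}w)$ touches $\mathcal D(e^{\tau\xi_0}w)$ from above at $\tau=0$. The latter is continuous and depends only on $\operatorname{Re}\tau$. Hence
$$k(a)=\mathcal D(w^a)-e^{A_1}F(w^a)$$
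is concave on every interval on which $\mathcal D(w^a)<(A_0+2)\epsilon$.

**Step 5: conclusion.** Take $\epsilon=e^{A_1}F(w)$. By (17) and (19), $\limsup_{a\to\infty}\mathcal D(w^a)\le A_0\epsilon$.

Let $(a_0,\infty)\subset(0,\infty)$ be the largest half-line on which $\mathcal D(w^a)<(A_0+2)\epsilon$. There $k$ is concave and bounded below, hence nondecreasing. So $k\le A_0\epsilon$, and $\mathcal D(w^a)\le(A_0+1)\epsilon$.

By continuity $a_0=0$ and $\mathcal D(w)\le(A_0+1)\epsilon$. Now (19) and (20) give the required $\chi$. ∎

## 7. Proof of Theorem 1

Write $E(t)=E(\varphi_t)$ and $\nu(t)=\nu_d(\varphi_t)$. Since $X$ is not KE, $E$, $y$ and $\|S_t-n\|_{L^1}$ never vanish. It therefore suffices to consider large $t$.

After acting by $K$, we may assume $w_t\in Y$. Since $\operatorname{osc}(\varphi_t-\psi_{w_t})\le C$, Lemmas 4(a), 6 and 7 give
$$0<\nu(t)\asymp\nu(w_t)\to0,\qquad\nu_{d+1}(\varphi_t)\ge c.$$

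Apply Proposition 9 at $w_t^a$, followed by Proposition 8 and (2). This gives $E\le C(1+a)y+Ce^{-\delta a}\nu$ for all $a\ge0$. Choosing $a=\delta^{-1}\log(2+\nu/y)$ yields
$$E\le Cy\log(2+\nu/y).\tag{21}$$

**Step 1: $y$ varies slowly.** Expand $\tilde u=\sum c_kf_k$ in unit eigenfunctions of $\Box$. Then
$$Z=\sum\nu_k|c_k|^2,\qquad B:=\|\bar\partial\nabla u\|^2=\sum\nu_k(1+\nu_k)|c_k|^2.$$
Put $\bar y=y(t-3)$. Since $\Box u=-\Delta u+|\nabla u|^2$, (6) gives
$$\partial_t\tilde u=-\Box\tilde u+\tilde u+O(\bar y^2).$$
We also have $\dot\sigma=-\tilde u\sigma$ and $\|\dot\omega\|_{L^2(\mu)}=\|\Delta u\|_{L^2(\mu)}\le C\bar y$. Therefore
$$\tfrac d{dt}\|\nabla u\|^2=-2B+O(\bar y^3),\qquad\tfrac d{dt}\|\tilde u\|^2=-2Z+O(\bar y^3).\tag{22}$$
The spectral gap gives $B-Z=\sum\nu_k^2|c_k|^2\ge c(Z-\nu\|\tilde u\|^2)$. So for some $\eta>0$,
$$\dot Z\le-2\eta Z+C\nu H+C\bar y^3.\tag{23}$$

The function $e^{\eta t/2}H$ is unbounded. Otherwise (6) and the criterion of [PSSW, Da] would make $X$ KE. Choose a large $t_0$ at which this function attains its maximum over $[0,t_0]$. Then $Z\le\eta H/2$ at $t_0$.

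As long as $Z\le\eta H$ on $[t_0,t]$, we have $H(t-3)\le e^{3\eta}H(t)$. At a first time with $Z=\eta H$, (23) would give
$$(Z-\eta H)'\le-\eta^2H+o(H)<0,$$
which is impossible. Hence
$$Z\le\eta H\quad\text{and}\quad\bar y\le Cy\qquad(t\ge t_0).\tag{24}$$

**Step 2: $\nu\le Cy$.** By Moser iteration, unit eigenfunctions of $\Box$ with eigenvalue at most $2$ are uniformly bounded. So Lemma 4(b) gives $|\frac d{dt}\sqrt\nu|\le C\sqrt B$.

Fix $t$ and put $\nu^*=\sup_{t'\ge t}\nu(t')$. Since $\nu\to0$,
$$\sqrt{\nu^*}\le C\int_t^\infty\sqrt B\,dt'.$$
For $j\ge0$, put $y_j=2^{-j}y(t)$ and $L_j=\log(2+\nu^*/y_j)$. Let $J_j\subset[t,\infty)$ be the interval on which $y_{j+1}<y\le y_j$.

By (5) and (21), $|J_j|\le CL_j/y_j$. By (6), (22) and (24),
$$\int_{J_j}B\le Cy_j^2+Cy_j^3|J_j|\le Cy_j^2L_j.$$
Cauchy–Schwarz on each $J_j$ now gives
$$\sqrt{\nu^*}\le C\sum_j\sqrt{y_j}\,L_j\le C\sqrt{y(t)}\,\log\big(2+\nu^*/y(t)\big).$$
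So $\nu^*/y(t)$ is bounded. With (21), we obtain
$$\nu\le Cy,\qquad E\le Cy.\tag{25}$$

**Step 3: the upper bound.** By (5) and (25), $\dot E\le-cE^2$. So $E\le C/t$. Since $y$ decreases, $\frac t2y(t)^2\le E(t/2)$. Hence $y\le C/t$.

**Step 4: the lower bound.** By (23)–(25), $\dot Z\le-2\eta Z+CH^{3/2}$. Using $Z\le\eta H$ once more,
$$\tfrac d{dt}\big(ZH^{-3/2}\big)\le-\tfrac\eta2\,ZH^{-3/2}+C.$$
So $\frac d{dt}y^{-1}=\frac12ZH^{-3/2}$ is bounded, and $y\ge c/t$. It follows that $E\ge\int_t^\infty y^2\ge c/t$.

**Step 5: conclusion.** By (6), (7) and (24),
$$cy\le\|S_t-n\|_{L^1(\mu)}\le\|S_t-n\|_\infty\le Cy.$$
This proves the curvature estimate for every $p$.

Integrating $\|u\|_\infty\le C/t$ gives $\operatorname{osc}(\varphi_t-\varphi_0)\le C\log t$. Finally, Lemma 4(a) shows that $\nu(0)>0$ and that
$$c\,e^{-2\operatorname{osc}(\varphi_t-\varphi_0)}\le\nu(t)\le Cy\le C/t.$$
This is the lower bound for the oscillation. ∎

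**Proof of Corollary 2.** If $X$ is KE, exponential smooth convergence gives conditions 2–4.

Suppose $X$ is not KE. Since $1\le q\le p$, Hölder's inequality gives $\|S_t-n\|_{L^1(\omega_t^n)}\le C\mathcal N_{p,q}(t)$. By Theorem 1 and §3.1, $\mathcal N_{p,q}(t)\ge c/t$ for $t\ge2$. So conditions 2 and 3 fail.

In the K-unstable case $\operatorname{osc}S_t\ge c$, because $S_t$ has mean $n$. In the K-semistable case,
$$\int_0^T\operatorname{osc}S_t\,dt\ge\operatorname{osc}\log\frac{\omega_T^n}{\omega_0^n}\ge\operatorname{osc}(\varphi_T-\varphi_0)-C\ge\tfrac12\log T-C.$$
So condition 4 fails in both cases. ∎

## References

[A+] C. Araujo et al., *The Calabi problem for Fano threefolds*, Cambridge Univ. Press, 2023.

[AK] D. Abramovich, K. Karu, Invent. Math. 139 (2000).

[BaM] S. Bando, T. Mabuchi, Adv. Stud. Pure Math. 10 (1987).

[Be] R. Berman, Invent. Math. 203 (2016).

[BiM] E. Bierstone, P. Milman, Publ. Math. IHÉS 67 (1988).

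[Bn] B. Berndtsson, Invent. Math. 200 (2015).

[CDS] X. Chen, S. Donaldson, S. Sun, *Kähler–Einstein metrics on Fano manifolds III*, J. Amer. Math. Soc. 28 (2015).

[CGZ] D. Coman, V. Guedj, A. Zeriahi, J. Reine Angew. Math. 676 (2013).

[CKS] E. Cattani, A. Kaplan, W. Schmid, Ann. of Math. 123 (1986).

[CLR] G. Comte, J.-M. Lion, J.-P. Rolin, Illinois J. Math. 44 (2000).

[CM] R. Cluckers, D. Miller, Duke Math. J. 156 (2011).

[CR] B. Clarke, Y. Rubinstein, Amer. J. Math. 135 (2013).

[CS] X. Chen, S. Sun, Ann. of Math. 180 (2014).

[CSW] X. Chen, S. Sun, B. Wang, Geom. Topol. 22 (2018).

[CW] X. Chen, B. Wang, J. Differential Geom. 116 (2020).

[Da] T. Darvas, *Comparison of the Calabi and Mabuchi geometries and applications to geometric flows*, arXiv, February 2016.

[DD] J. Denef, L. van den Dries, Ann. of Math. 128 (1988).

[DH] T. Darvas, W. He, Trans. Amer. Math. Soc. 369 (2017).

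[Do] S. Donaldson, *The Ding functional, Berndtsson convexity and moment maps*, arXiv:1503.05173.

[Ka] M. Kashiwara, *The asymptotic behavior of a variation of polarized Hodge structure*, Publ. RIMS 21 (1985).

[La] S. T. Lam, *Complete asymptotics of the Kähler–Ricci flow on K-semistable Fano manifolds*, arXiv:2612.13494.

[Li] C. Li, J. Reine Angew. Math. 733 (2017).

[LWX] C. Li, X. Wang, C. Xu, Ann. Sci. Éc. Norm. Supér. 51 (2018).

[Pa] A. Parusiński, Trans. Amer. Math. Soc. 344 (1994).

[PSSW] D. H. Phong, J. Song, J. Sturm, B. Weinkove, J. Differential Geom. 81 (2009).

[ST] N. Sesum, G. Tian, J. Inst. Math. Jussieu 7 (2008).

[SW] S. Sun, Y. Wang, J. Reine Angew. Math. 699 (2015).

[Ye] R. Ye, Commun. Math. Stat. 3 (2015).

[ZQ] Q. S. Zhang, *A uniform Sobolev inequality under Ricci flow*, Int. Math. Res. Not. (2007).

[ZS] S. Zhang, Compositio Math. 104 (1996).
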